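# A nearly quadratic lower bound for laws of symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every law of the symmetric group $S_n$ has length at least $n^{2-o(1)}$. Equivalently, every nontrivial word of length $L$ in a free group lies outside some subgroup of index at most $L^{1/2+o(1)}$. The best previous bounds were linear.

## 1. Introduction

A nontrivial element $w$ of the free group $F_2=\langle x,y\rangle$ is a *law* for a group $G$ if $w(g,h)=1$ for all $g,h\in G$. Let $\alpha(n)$ be the length of the shortest law for $S_n$. Let $D(w)$ be the least index of a subgroup of $F_2$ not containing $w$. Then $w$ is a law for $S_n$ exactly when $D(w)>n$.

Buskin [4] proved $\alpha(n)\ge 2n-3$. Bradford and Thom [2, Problem 4.3] asked for new lower bounds, "say of the form $\Omega(n\log n)$ or $\Omega(n^2)$". The best bound to date is
$$\alpha(n)\ge \tfrac52n-O(1),$$
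due to Beker, Milićević and Mrazović [1], who point out that even superlinearity is open. A quadratic bound for the special laws $uv^{-1}$, with $u,v$ positive words, follows from Robson's theorem on permutation automata [9]. The best upper bound is $\exp(O(\log^4n\log\log n))$, due to Kozma and Thom [7].

**Theorem 1.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that every nontrivial $w\in F_2$ satisfies*
$$D(w)\le C_\varepsilon|w|^{1/2+\varepsilon}.$$
*Equivalently, $\alpha(n)\ge n^{2-o(1)}$.*

This settles superlinearity. It gives the first bound requested in [2], and the second up to a factor $n^{o(1)}$, which we do not remove. Any exponent greater than $2$ would also improve Robson's bound for positive words.

The theorem holds in every free group, with a constant independent of the rank. Indeed, a word of length $L$ involves at most $L$ generators, and $F_2$ contains $L$ elements of length $O(\log 2L)$ that freely generate a subgroup.

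**Outline.** We must map the path labelled $w$ into a small Schreier graph without identifying its endpoints. Suppose $|w|=n^2$, and divide the path into $n$ arcs of length $n$. We route the middle parts of all these arcs through one random Schreier graph with slightly more than $n$ vertices. Many arcs enter or leave it through the same edge, and we tell them apart by the neighbouring letters. What remains is a forest with shorter arcs, to which we apply the procedure again.

Periodic subwords obstruct this, because their neighbouring letters carry little information. We wind them around short cycles, at the price of discarding a small random set of leaves. An arc whose leaves were discarded is handled in another independent trial.

The probabilistic input is Lemma 2, which controls walks of nearly linear length in random Schreier graphs. The usual exposure argument [3] requires the whole walk to be injective and stops at the square root of the degree. See [5, §3] for the difficulty in going further.

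We also use Stallings folding [11], the Fine–Wilf theorem [6] and heavy-path decomposition [10]. Aperiodic subwords were used as markers by Robson [8], and long powers of a generator are wound around short cycles in [1]. Apart from the Fine–Wilf theorem, the only results we quote are Chernoff's inequality and Chebyshev's estimates for primes.

## 2. Folded graphs and periods

Graphs are finite, have no isolated vertices, and have directed edges labelled $x$ or $y$. Traversing an edge backwards reads the inverse letter. A graph is *folded* if at each vertex each of the four letters can be read in at most one way. Thus a folded graph is a pair of partial permutations, and it extends to a pair of permutations of its vertex set. To *fold* a graph is to identify repeatedly two edges that read the same letter from the same vertex.

Paths do not backtrack, and $|P|$ is the number of edges of $P$. An *arc* is a path without repeated edges whose interior vertices have degree two. A *leaf* is a vertex of degree one.

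A *model* of a folded graph $\Gamma$ is a label-preserving map to a folded graph under which no leaf has the same image as any other vertex. The leaves of the image are exactly the images of the leaves of $\Gamma$. The *cost* $c(\Gamma)$ is the least number of vertices in the image of a model.

* **(C1)** Cost is subadditive over disjoint unions.
* **(C2)** If a model $\Gamma\to\Gamma'$ sends leaves to leaves, then $c(\Gamma)\le c(\Gamma')$.
* **(C3)** *Severing* an edge $a\to b$, that is, replacing it by edges $a\to b'$ and $a'\to b$ with new leaves $a',b'$, does not decrease cost.

The first two facts are immediate. For (C3), take the image of a model, delete the images of $a'$ and $b'$, and restore the edge.

A nonempty path with label $a_1\cdots a_m$ has *period* $q\ge1$ if $a_i=a_{i+q}$ whenever both are defined. Write $\operatorname{per}(P)$ for its least period. We call $P$ *$\delta$-periodic* if $\operatorname{per}(P)\le\delta$, and a *$\delta$-break* otherwise. A nonempty path of length at most $\delta$ is $\delta$-periodic. A $\delta$-periodic path contains no $\delta$-break. A break is *minimal* if no proper initial subpath is a break.

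The Fine–Wilf theorem implies that a word of length at least $q+r$ with periods $q$ and $r$ has period $\gcd(q,r)$. We need three consequences.

* **(F1)** If $\operatorname{per}(P)=q$ and a subpath of length at least $q+r$ has period $r$, then $q\mid r$. In particular, subpaths of length at least $2q$ have least period $q$.
* **(F2)** If two paths in a folded forest, with least periods $q$ and $r$, share at least $q+r$ edges, then $q=r$ and their union is a path of period $q$.
* **(F3)** If $\delta\ge1$ is an integer, every minimal $\delta$-break ends in a $\delta$-break of length at most $2\delta+1$.

In (F2), foldedness forces the two paths to continue along the same edges. For (F3), let $q\le\delta$ be the least period of the break with its last edge removed. If its last $2\delta+1$ edges had a period $r\le\delta$, then $q\mid r$ by (F1). The whole break would then have period $q$.

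In a folded forest, a path $P$ with $|P|\ge2\operatorname{per}(P)$ extends to a unique maximal path of period $\operatorname{per}(P)$. We call this its *line*.

## 3. Routing through random permutations

**Lemma 2.** *There is an absolute constant $C_0\ge1$ with the following property. Read a reduced word of length $m\le N/2$ from a uniformly random vertex of the Schreier graph of two independent uniform elements of $S_N$. Let $e_1,\dots,e_m$ be the edges traversed, disregarding direction. Then for every $i$,*
$$\mathbb P(e_i=e_j\text{ for some }j\ne i)\le C_0\,m\log(2m)/N .$$

*Proof.* Let $v_0,\dots,v_m$ be the vertices visited. Consider nonempty intervals $I=(s,t]=\{s+1,\dots,t\}$. Call $i\in I$ *single in $I$* if $e_i\ne e_j$ for every other $j\in I$. Call $I$ *tame* if at least half of its elements are single in $I$, and *closed* if $v_s=v_t$.

Fix $i\in(s,t]$. The vertex $v_s$ is uniform and independent of the permutations. Starting from $v_s$, expose the walk given by letters $s+1,\dots,i-1$, ending at some vertex $a$. Starting again from $v_s$, expose the walk given by the inverses of letters $t,t-1,\dots,i+1$, ending at some vertex $b$.

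If $(s,t]$ is closed and $i$ is single in it, then the edge reading letter $i$ from $a$ is unexposed and leads to $b$. This has probability at most $1/(N-m)\le2/N$. Averaging over $i$ gives
$$\mathbb P(I\text{ is closed and tame})\le4/N. \tag{1}$$

Suppose $i<j$ and $e_i=e_j$. If the two traversals have the same direction, then $(i,j]$ is closed. Otherwise $(i,j-1]$ is closed, and it is nonempty because the word is reduced. Either way we obtain a closed proper subinterval of any interval containing $i$ and $j$. Each closed interval arises in this way from at most three indices. Hence a minimal non-tame interval $I$ contains at least $|I|/6$ closed tame intervals.

Let $h$ be the power of two with $h/2<|I|\le h$. Then $I$ lies in one of $O(m/h)$ intervals $(bh,(b+2)h]$ with $b$ an integer. By (1), each of these contains on average at most $16h^2/N$ closed tame intervals. It therefore contains at least $h/12$ of them with probability $O(h/N)$. Summing over $b$ and $h$, all intervals are tame except with probability $O(m\log(2m)/N)$.

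Finally, if all intervals are tame and $e_i$ is repeated, then one of at most $2m$ specified intervals is closed and tame. By (1), this has probability at most $8m/N$. ∎

Let $Q_1,\dots,Q_k$ be edge-disjoint arcs of length at most $\Lambda$ in a folded graph $\Gamma$. In each arc choose two vertex-disjoint subpaths of length $d$, called its *windows*. Fix $h\ge2$. The *context* of a window edge is the path of length $h$ that starts with this edge and runs away from the other window. We assume it stays within the arc. Two window edges *match* if their contexts have the same label.

A *shortcut* is the following operation. Select an edge in each window. Delete the part of each $Q_i$ between its two selected edges, so that their contexts now start at new leaves. Glue the new leaves together in groups, and fold. Within a group, the contexts must have the same first letter and pairwise distinct labels. Folding then merges only proper initial parts of contexts, and each group becomes a single leaf, called a *door*.

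**Lemma 3.** *Suppose that for each $i$, and each selection of one edge from every window of the other arcs, there are at most $\mu$ matching pairs consisting of a selected edge and a window edge of $Q_i$. Then for some*
$$N=O\big((\Lambda/d)^2\,(\mu+\Lambda\log(2\Lambda)\log(4k))\big)$$
*there is a shortcut, with at most $8N/\Lambda$ doors, whose result $\Gamma'$ satisfies*
$$c(\Gamma)\le N+c(\Gamma').$$
*The corresponding inequality also holds when this shortcut is restricted to any subgraph that contains all or none of the edges of each $Q_i$.*

*Proof.* Put $\sigma=\Lambda/d$ and $N_0=\lceil4C_0\Lambda\log(2\Lambda)\rceil$. Take a random Schreier graph on $N_0$ vertices, and mark each edge independently with probability $\theta=1/(2\Lambda)$. A vertex is an *option* for $Q_i$ if the walk from it with the label of $Q_i$ meets marked edges at exactly two steps, one in each window, and these two edges are distinct.

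Fix a step in each window. By Lemma 2, with probability at least $1/2$ neither of the corresponding edges is repeated. Given this, they are the only marked edges on the walk with probability at least $\theta^2(1-\theta)^\Lambda\ge\theta^2/2$. So the expected proportion of options is at least
$$d^2\theta^2/4=1/(16\sigma^2).$$

Let $G$ be the disjoint union of $\lceil128\sigma^2(\log(4k)+\mu/N_0)\rceil$ independent copies, and let $N$ be its number of vertices. By Chernoff's inequality, with probability at least $3/4$ every $Q_i$ has more than $\mu$ options. By Markov's inequality, with probability at least $3/4$ there are at most $4N/\Lambda$ marked edges. Fix an outcome with both properties.

Choose options for $Q_1,\dots,Q_k$ in turn, selecting the window edges that go to marked edges. Require that two matching selected edges never go to the same marked edge. A walk with a given label is determined by the edge it traverses at any one step. Thus at most $\mu$ options are excluded at each turn, and the choices can be made.

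Orient each selected edge towards the part of its arc that will be deleted. Group the new leaves according to the oriented marked edge to which their edges map. This defines a shortcut with at most $8N/\Lambda$ doors.

Take the image of an optimal model of $\Gamma'$. Remove the marked edges from $G$, and identify the image of each door with the head of its oriented marked edge. The door's edge takes the place of the removed edge at that vertex, so the result is folded. Mapping the deleted parts of the $Q_i$ along their chosen walks gives a model of $\Gamma$. The same construction works for the stated subgraphs. ∎

## 4. The inductive statement

From now on, fix an integer $J\ge2$, let $R$ be a large integer, and put $n=R^J$. Constants in $O(\cdot)$ may depend on $J$. We write $A\lesssim B$ if $A\le B(\log R)^C$ with $C$ independent of $R$. An exponent $C$ in a conclusion may depend on $J$ and on the exponents in the hypotheses, and $R$ is large in terms of all of these. The induction has only $2J+1$ steps.

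**Definition.** A folded forest $T$ has *type $(\delta,\Lambda)$* if its leaves are divided into *clean leaves* and *doors* and the following hold.

* **(T1)** $T$ has $\lesssim n^3$ edges. It is a union of $\lesssim n$ paths, each of which is $\delta$-periodic or has length at most $\Lambda$.
* **(T2)** If $t$ is clean and a path $W$ satisfies $\operatorname{dist}(t,W)\le\operatorname{per}(W)\le\delta$, then $|W|\lesssim R\operatorname{per}(W)$.
* **(T3)** The doors have weights $\omega(t)\ge\delta$ with $\sum\omega(t)\lesssim nR^5$. Every $\delta$-periodic path starting at a door $t$ has length at most $\omega(t)$.

Such a forest has $\lesssim n$ leaves and branch vertices. By subdividing, we may therefore take the paths in (T1) to be edge-disjoint arcs. We call these arcs *segments*.

For a set $S$ of leaves, let $T[S]$ be the union of the paths joining distinct elements of $S$. By (C2), any subforest whose leaves all lie in $S$ has cost at most $c(T[S])$.

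Let $\mathsf C(\delta,\Lambda)$ be the following assertion.

> For every forest $T$ of type $(\delta,\Lambda)$ and every $\eta>0$ with $1/\eta\lesssim1$, there is a random set $S$ of leaves such that $\mathbb P(t\notin S)\le\eta$ for every leaf $t$, and $c(T[S])\lesssim nR^8$ for every outcome.

**Proposition 4.**

1. *If $\delta=R^j$ with $0\le j<J$, then $\mathsf C(\delta,\delta)$ implies $\mathsf C(\delta,\delta R^3)$.*
2. *If $\ell=R^j$ with $0\le j\le J$, then $\mathsf C(\ell/R,\ell R^2)$ implies $\mathsf C(\ell,\ell)$.*

*Proof of Theorem 1, assuming Proposition 4.* A forest of type $(1/R,R^2)$ has $\lesssim nR^2$ edges, so $\mathsf C(1/R,R^2)$ is trivial. Applying parts 2 and 1 alternately gives $\mathsf C(n,n)$.

Given $\varepsilon$, choose $J\ge2$ with $9/(2J)\le\varepsilon$. We may assume $|w|$ is large. Let $R$ be the least integer with $R^{2J}\ge2|w|$, so that $n=O(|w|^{1/2})$. Choose a letter $a$ such that $awa^{-1}$ is reduced; at most two of the four letters are excluded. Choose a letter $b\ne a^{\pm1}$, and let $T$ be the path labelled
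$$b\,a^n\,w\,a^{-n}\,b^{-1}.$$

It has length at most $n^2$. An $n$-periodic path starting at either endpoint has length at most $n$, since its first letter $b$ is followed by $a^n$. Thus $T$ has type $(n,n)$, with both endpoints as doors of weight $n$.

Apply $\mathsf C(n,n)$ with $\eta=1/3$. Some outcome contains both endpoints, so $c(T)\le nR^9$. Extend an optimal model to a pair of permutations. The endpoints have distinct images, so a conjugate of $w$ acts nontrivially. Hence
$$D(w)\le n^{1+9/J}=O(|w|^{1/2+\varepsilon}).\qquad∎$$

It remains to prove Proposition 4. We first record what independent trials give.

**Lemma 5.** *Assume $\mathsf C(\delta,\Lambda)$, and let $T$ have type $(\delta,\Lambda)$.*

*(a) Given $\lesssim n$ sets of $O(1)$ leaves each, there are $O(\log R)$ sets $S$, each with $c(T[S])\lesssim nR^8$, such that every given set lies in one of them.*

*(b) If $O(1)$ leaves in each component are prescribed, the random set in $\mathsf C(\delta,\Lambda)$ can be required always to contain them.*

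*Proof.* Take $\eta$ so small that each given set lies in $S$ with probability at least $1/2$. Among $O(\log R)$ independent samples, with probability at least $1/2$ every given set lies in some sample. This proves (a).

For (b), let each component use the first sample that contains its prescribed leaves. The probability that this sample exists and omits a particular leaf is at most $\sum_{i\ge0}2^{-i}\eta=2\eta$. Conditioning on all components finding a sample raises this to at most $4\eta$. The cost bound follows from (C1) and (C2). Now replace $\eta$ by $\eta/4$. ∎

## 5. Cutting an arc

Severing an arbitrary edge may create leaves that violate (T2). The next lemma gives a way to disconnect an arc so that all new leaves are clean.

Put $K=\lceil(\log R)^2\rceil$. A *$\delta$-handle* is a path that is a concatenation of $K$ $\delta$-breaks.

**Lemma 6.** *Let $0<\delta\le n$, and let $P$ be a $\delta$-handle of length at most $n^4$. There is a decomposition $P=P_-\rho P_+$, in which each of $P_\pm$ contains two consecutive breaks. There are also trees $A_\pm$, attached to $P_\pm$ at the endpoints of $\rho$, with the following properties.*

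*(a) If $P$ is an arc of a folded graph, replacing $\rho$ by the disjoint trees $A_-$ and $A_+$ gives a folded graph of no smaller cost.*

*(b) Each $A_\pm$ has $\lesssim\delta+1$ edges, and has exactly one edge if $\delta<1$. It is a union of $O(1)$ paths, each $\delta$-periodic or a single edge.*

*(c) Suppose $P_-\cup A_-$ lies in a folded forest and meets the rest of it only at the initial vertex of $P$. Let $t$ be a leaf of this forest in $A_-$. If $\operatorname{dist}(t,W)\le\operatorname{per}(W)\le\delta$, then $|W|\le20R\operatorname{per}(W)$. The symmetric statement holds for $P_+\cup A_+$.*

We call this operation *cutting the handle*. The trees $A_\pm$ are its *plugs*, and $P_\pm\cup A_\pm$ are its *halves*. We fix one such cut for each handle.

The two breaks in $P_\pm$ act as a barrier:

> **(B)** If $W$ is $\delta$-periodic and $\operatorname{dist}(t,W)\le\delta$ in a forest, then no path from $t$ to a vertex of $W$ contains $P_-$ or $P_+$.

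Indeed, such a path is a concatenation of at most two $\delta$-periodic paths, so it cannot contain two consecutive breaks.

*Proof of Lemma 6.* We use induction on the least $i\ge0$ with $\delta<(R/2)^i$. This integer is at most $J+1$.

Call a line of $P$ a *run* if its least period $q$ is at most $\delta$ and its length is at least $Rq$. Start with an edge $\rho$ in the middle break, and set $q=1/2$. Whenever a run of least period $r\ge2q$ lies within distance $r$ of $\rho$, replace $\rho$ by that run and $q$ by $r$.

This process stops after $O(\log R)$ steps. Each step moves along at most two $\delta$-periodic paths, and hence past $O(1)$ breaks. The final $\rho$ therefore has two whole breaks on each side.

*Case 1: $\rho$ is the initial edge.* This includes the base case $\delta<1$. Sever $\rho$. Then (a) and (b) hold. By (B), a path $W$ violating (c) would be a copy of a subpath of $P$. It would extend to a run within distance $\operatorname{per}(W)$ of $\rho$, contrary to the stopping rule.

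*Case 2: $\rho$ is a run of least period $q$.* Put $a=\lfloor|\rho|/q\rfloor\ge R$. The product of the integers within distance $3K$ of $a$ is positive and has logarithm $\lesssim1$. By Chebyshev's estimate, some prime $p\lesssim1$ divides none of them.

Wind $\rho$ around a cycle of length $pq$ with the same periodic label. Its endpoints divide the cycle into two arcs, each of length at least $3Kq$. Since $P$ is reduced and $\rho$ is maximal, the resulting graph is folded. By (C2), its cost is no smaller.

Put $\delta'=2q/R$. Each subpath of the cycle of length $2q$ is a $\delta'$-break. In each of the two arcs choose a $\delta'$-handle of length $2Kq$ at distance at least $10q$ from the ends, and cut it by induction. The small plugs produced have at most $q$ edges each.

The cycle has now become two trees $A_\pm$. Each consists of a path $Z$ of least period $q$, extending at least $10q$ on both sides of the attachment point, with a small plug at each end. It has at most $(p+2)q\le Rq$ edges. This proves (a) and (b).

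For (c), put $r=\operatorname{per}(W)$ and suppose $|W|>20Rr$. By (B), $W\subseteq P_-\cup A_-$.

* If $r\le\delta'$, this contradicts the induction hypothesis.
* If $r\ge2q$, then $W\cap P_-$ has length at least $Rr$. It has least period $r$ by (F1), and it lies within distance $r$ of the first vertex of $\rho$. This contradicts the stopping rule.
* If $\delta'<r<2q$, then $|W|>40q$ and $W$ comes within $2q$ of $t$. The small plug containing $t$ has at most $q$ edges, and the next $10q$ edges of $Z$ form an arc. Hence $W$ contains at least $8q$ edges of $Z$. By (F2), $r=q$ and $W\cup Z$ is a path. The attachment point is interior to $Z$, so $W\subseteq A_-$. Thus $|W|\le Rq$, a contradiction. ∎

## 6. Two families of low cost

A *bar* is a tree consisting of a path, its *shaft*, with one half of a cut handle attached at each end. Each half is attached at the endpoint of the original handle that it contains.

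We use the following consequence of Lemma 5(a) twice.

> **(∗)** Let $\Gamma$ be a disjoint union of $\lesssim n$ bars. Suppose that $O(1)$ applications of Lemma 3, each with $N\lesssim nR^8$, followed by cutting handles, turn $\Gamma$ into a forest of type $(\delta,\Lambda)$. Suppose each bar gives rise to $O(1)$ leaves. If $\mathsf C(\delta,\Lambda)$ holds, then $c(\Gamma)\lesssim nR^8$.

To see this, use Lemma 5(a) to divide the bars into $O(\log R)$ groups, such that the leaves arising from each group lie in a single set $S$ supplied by that lemma. Restricting the operations to one group produces a subforest whose leaves lie in $S$. So each group has cost $\lesssim nR^8$, and (C1) applies.

**Lemma 7.** *Let $\delta=R^j$ with $0\le j<J$, and assume $\mathsf C(\delta,\delta)$. Let $\Gamma$ be a disjoint union of $\lesssim n$ bars, whose shafts and handles have length at most $\delta R^3$. Suppose each handle, read in a suitable direction, consists of $K$ minimal $\delta$-breaks. Suppose each shaft has the form*
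$$X\,B\,I\,Y\,I'B'X',$$
*where $|X|=|X'|=4\delta$, $|I|=|I'|=\delta$, $|Y|\ge1$, and $B$ and the reverse of $B'$ are minimal $\delta$-breaks. Then $c(\Gamma)\lesssim nR^8$.*

*Proof.* Apply Lemma 3 to the shafts with $\Lambda=\delta R^3$, windows $I,I'$, and contexts of length $4\delta$. By (F3), every context contains a $\delta$-break. Two edges in the same window cannot match, since their contexts would then have a period less than $\delta$. Hence we may take $\mu\lesssim n$, and
$$N\lesssim R^6(n+\delta R^3)\lesssim nR^8.$$

The shortcut splits each bar into two trees with one new leaf each, so its result is a forest. Each of these trees is a union of $\lesssim1$ $\delta$-periodic paths and has $\lesssim\delta R^3$ edges. This gives (T1) for type $(\delta,\delta)$. The plug leaves are clean by Lemma 6(c).

A $\delta$-periodic path starting at a door cannot contain a whole context. We may therefore give each door weight $4\delta$. The total weight is at most $32N/R^3\lesssim nR^5$. Now apply (∗). ∎

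For a path of least period $q$ and length at least $2q$, its *class* is its period word, taken up to cyclic rotation and inversion.

**Lemma 8.** *Let $\ell=R^j$ with $0\le j\le J$, put $\delta=\ell/R$, and assume $\mathsf C(\delta,\ell R^2)$. Let $\Gamma$ be a disjoint union of $\lesssim n$ bars made with $\delta$-handles of length $2K\ell$. Suppose each shaft $Q$ satisfies*
$$\delta<\operatorname{per}(Q)\le\ell,\qquad 2\ell\le|Q|\lesssim nR^5.$$
*Suppose the shafts in any class of period $q$ have total length $\lesssim qnR^5$. Then $c(\Gamma)\lesssim nR^8$.*

*Proof.* We maintain a family of *active* arcs, initially the shafts. There is one round for each
$$\Lambda=nR^6,\ nR^5,\ \dots,\ \ell R^3 .$$
At the start of round $\Lambda$, all active arcs have length at most $\Lambda$. Apply Lemma 3 to those longer than $\Lambda/R$, if there are any. Put $d=\lfloor\Lambda/(4R)\rfloor$, take as windows the edges numbered $d+1,\dots,2d$ from either end, and use contexts of length $2\ell$.

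Each treated arc leaves two pieces. These pieces, with their contexts omitted, replace it as active arcs. Their lengths lie between $\ell R^2/6$ and $\Lambda/R$. There are $O(1)$ rounds, so each bar produces $O(1)$ active arcs.

By (F1), matching edges lie on arcs of the same class. In a window of least period $q$, matching edges are at least $q$ apart. A selected edge therefore matches at most $4d/q$ window edges of a given arc. The number of treated arcs in that arc's class is $\lesssim qnR^5/(\Lambda/R)$. Thus we may take $\mu\lesssim nR^5$, and
$$N\lesssim R^2(nR^5+\Lambda)\lesssim nR^8.$$

After the last round, cut a handle of length $2K\ell$ in each remaining active arc that was created during the rounds. This is possible because every subpath of length $2\ell$ is a $\delta$-break. Every piece of a bar now contains at most one door, so the result is a forest. It is a union of $\lesssim n$ paths of length at most $\ell R^2$, and its plug leaves are clean.

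Every context is a $\delta$-break, so each door may be given weight $2\ell$. The doors from round $\Lambda$ have total weight at most
$$16\ell N/\Lambda\lesssim nR^4+\ell R^2\lesssim nR^5.$$
The forest has type $(\delta,\ell R^2)$, and (∗) applies. ∎

## 7. Proof of Proposition 4(1)

Assume $\mathsf C(\delta,\delta)$, and let $T$ have type $(\delta,\delta R^3)$.

Consider a segment that is not a union of at most $10K$ $\delta$-periodic paths. Its length is at most $\delta R^3$. From each end, read off in turn $K$ minimal breaks, $4\delta$ edges, one minimal break, and $\delta$ edges. Each reading is covered by $2K+7$ $\delta$-periodic paths, so both can be completed and they do not meet. The segment thus has the form $PQP'$, with handles $P,P'$ and shaft $Q$ as in Lemma 7.

Call each such $Q$ a *gap*. The components left after deleting the edges and interior vertices of the gaps are *blocks*. Cutting all handles turns $T$ into a family of bars together with a forest $U$, which has one component for each block. The union of the bars has cost $\lesssim nR^8$ by Lemma 7.

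The forest $U$ has type $(\delta,\delta)$. Condition (T1) follows from the construction and Lemma 6(b). The plug leaves are clean by Lemma 6(c). By (B), the conditions at the old leaves are inherited from $T$.

**Selecting leaves.** We phrase this step so that it can be reused in Section 8. Call each gap a *link*, and let $H$ be the incidence forest of blocks and links. Root each component of $H$ at a block. For each node with children, declare one child with the most descendants *heavy*, and the other children *light*. A path to the root contains $O(\log R)$ light nodes.

The *port* of a block for an adjacent link is the set of plug leaves, in the corresponding component of $U$, that come from that link's handles. It has $O(1)$ elements.

Apply Lemma 5(b) to $U$ with error $\eta'$, prescribing the ports of each block for its parent and its heavy child. Let $S'$ be the resulting random set. Working down $H$, we *keep* nodes as follows.

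* Every root is kept.
* A link is kept if its parent is kept and the parent's port for it lies in $S'$.
* A non-root block is kept if its parent is kept.

Let $S$ consist of the leaves of $T$ that lie in $S'$ and in kept blocks. A heavy child of a kept node is always kept. A union bound therefore gives
$$\mathbb P(t\notin S)=O(\eta'\log R).$$
This is at most $\eta$ for a suitable $\eta'$ with $1/\eta'\lesssim1$.

The forest $T[S]$ lies in the union of the kept blocks and links. If it contains an edge of an arc $PQP'$, it contains the whole arc, and both corresponding ports lie in $S'$. Cutting its handles therefore produces some of the bars, together with a subforest of $U$ whose leaves lie in $S'$. Lemma 6(a), (C1) and (C2) give $c(T[S])\lesssim nR^8$. ∎

## 8. Proof of Proposition 4(2)

Put $\delta=\ell/R$, assume $\mathsf C(\delta,\ell R^2)$, and let $T$ have type $(\ell,\ell)$. All its segments are $\ell$-periodic. Call a segment *long* if its least period exceeds $\delta$ and its length exceeds $\ell R^2$.

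In this section, a line means the line of a long segment. It is *pinned* if one of its ends is a door, and *free* otherwise. A line of least period $q$ has length greater than $R^2q$. By (T2),
$$\text{its distance from every clean leaf exceeds }q. \tag{2}$$
In particular, free lines contain no leaves.

### Step 1. Extending the free lines

Extend each free line periodically at both ends by a *tail* of length $(2K+2)\ell$, and fold. This gives a forest $T^+\supseteq T$. By maximality of the lines, each tail leaves $T$ immediately. By (F2), two distinct lines, including any tails, share fewer than $2\ell$ edges.

Write each long segment as $XPQP'X'$ and each tail as $XP$, where
$$|X|=|X'|=2\ell,\qquad |P|=|P'|=2K\ell.$$
Another line can enter a long segment only through one of its ends, and two tails can share only an initial part. Hence the paths $PQP'$ and the final parts $P$ of the tails are arcs of $T^+$, each disjoint from all extended lines except its own. The paths $P,P'$ are $\delta$-handles.

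Call the paths $Q$ gaps, and define the blocks of $T^+$ as before. Cut all handles, and set aside the gaps, the halves adjacent to gaps, and the outermost halves of the tails. What remains is a forest $U$ with one component for each block.

**Claim.** *$U$ has type $(\delta,\ell R^2)$.*

Condition (T1) is immediate, and the plug leaves are clean. Let $t$ be a leaf of $T$, and let $W$ be a path in $U$ with $\operatorname{dist}(t,W)\le r=\operatorname{per}(W)\le\delta$. By (B), $W$ lies in $T^+$. By (F2), it shares fewer than $q+r$ edges with a tail of least period $q$.

If $t$ is a door and $W$ starts at $t$, then $|W|\le\omega(t)+2\ell\le3\omega(t)$. So (T3) holds after tripling the weights.

If $t$ is clean, then by (2) the point of $W$ nearest to $t$ lies in $T$. Thus $W$ consists of $W_0=W\cap T$ and at most two end portions, each in a tail. If $W$ enters a tail of least period $q$, then (2) gives $|W_0|>q-r$. Therefore
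$$|W|\le3|W_0|+4r.$$
Either $|W_0|<2r$, or $W_0$ has least period $r$ and (T2) for $T$ applies to it. In both cases $|W|\lesssim Rr$. This proves the claim.

### Step 2. The pinned lines

At a door $t$ there start at most $2q$ lines of a given class of period $q$, and each has length at most $\omega(t)$. By (T3), the bars whose shafts are the gaps on pinned lines satisfy Lemma 8. Their union has cost $\lesssim nR^8$.

### Step 3. Winding the free lines

Deleting the gaps from an extended free line leaves paths that we call its *zones*. Each zone lies in a block, and begins and ends with a handle. Different zones of one line lie in different blocks. We claim that
$$\text{the total length of all zones is }\lesssim n\ell R^2. \tag{3}$$

The tails contribute $\lesssim n\ell$. Any other edge of a zone lies in a segment of length at most $\ell R^2$, or within $(2K+2)\ell$ of an end of a segment. For $\delta$-periodic segments this follows from (F2). There are $\lesssim n\ell R^2$ such edges.

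To control overlaps between lines, root each component of $T$. For all but $4\ell$ edges $e$ of a line, the path of length $2\ell$ that starts with $e$ and heads towards the root stays on the line. By (F2), an edge has this property for at most one line. There are $\lesssim n$ lines, so (3) follows.

Fix $\eta'\le1/2$ with $1/\eta'\lesssim1$. Consider an extended free line of least period $q$, with zones of lengths $z_1,z_2,\dots$ and total zone length $z$. Number its vertices consecutively. Choose a uniformly random prime
$$p\in(\Theta z/q,\ 2\Theta z/q],$$
where $\Theta$ is a sufficiently large fixed power of $\log R$. Two zones *collide* if they contain vertices congruent modulo $pq$.

If zones $i\ne j$ collide, then $p$ divides one of at most $2(z_i+z_j)/q$ specified nonzero integers of absolute value at most $n^4$. Each of these has $O(\log R)$ prime factors. By Chebyshev's estimate, there are $\Omega(\Theta z/(q\log R))$ available primes. For suitable $\Theta$, therefore,
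$$\mathbb P(\text{zones }i,j\text{ collide})\le\eta'(z_i+z_j)/z. \tag{4}$$

The *links* are now the extended free lines and the individual gaps on pinned lines. Contracting the blocks turns the links into edge-disjoint paths covering a forest. So the incidence graph $H$ of blocks and links is a forest. Define roots, heavy children and ports as in Section 7. The port of a block for a free line comes from the two handles of its zone.

For each free line, condition $p$ on the zones of its parent and its heavy child not colliding. By (4), this event has probability at least $1/2$. *Reject* any other child whose zone collides with one of these two zones, or with another zone at least as long as itself. The child with zone $i$ is rejected with probability at most
$$2\eta'\Big(2+\sum_{j:\,z_j\ge z_i}\frac{2z_j}{z}\Big)\le8\eta'.$$

The parent's zone and the unrejected zones map to pairwise disjoint subpaths of the periodic cycle of length $pq$. Join them, in their cyclic order, by the missing parts of this cycle. Each joining path is the shaft of a new bar, whose ends are the adjacent handle halves set aside in Step 1.

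There are $\lesssim n$ new bars. By (3), their shafts have total length $\lesssim n\ell R^2$. They form a forest of type $(\delta,\ell R^2)$ with no doors and with $O(1)$ leaves per component. Prescribing all its leaves in Lemma 5(b) shows that this forest has cost $\lesssim nR^8$.

### Step 4. Assembly

Choose $S'$ for $U$, and define the kept nodes and the set $S$, as in Section 7, with one change: rejected blocks are not kept. A heavy child of a kept node is still always kept. Hence
$$\mathbb P(t\notin S)=O(\eta'\log R),$$
which is at most $\eta$ for suitable $\eta'$.

Let $\Gamma$ consist of the kept blocks, the kept gaps on pinned lines, and the joining paths of the kept free lines. It is folded, because each joining path continues periodically from the free ends of two handles.

The union in $T^+$ of the kept blocks and kept links is connected within each component, so it contains $T[S]$. Map this union to $\Gamma$ by the identity on kept blocks and on gaps of pinned lines, and by reduction modulo $pq$ on each kept free line. These rules agree on the zones in kept blocks. A block that is not kept meets at most one kept link, namely its parent, so the map is well defined.

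No leaf of $T$ lies on an extended free line. The map therefore restricts to a model of $T[S]$. Its image $\Gamma_1$ has no leaves outside $S$.

Consequently, if $\Gamma_1$ contains an edge of a handle, it contains the whole handle, the adjacent shaft and the handle at the other end. That handle belongs to a kept link, and the corresponding port lies in $S'$. Cutting the handles in $\Gamma_1$ thus produces some of the bars from Steps 2 and 3, together with a subforest of $U$ whose leaves lie in $S'$. By Lemma 6(a), (C1) and (C2),
$$c(T[S])\le c(\Gamma_1)\lesssim nR^8.$$

This proves Proposition 4, and with it Theorem 1. ∎
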